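\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\def\ts{{\tt s}}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\ep{\epsilon}
\def\cD{\mathcal D}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\cP{\mathcal P}
\def\cT{\mathcal T}
\def\cU{\mathcal U}
\def\cV{\mathcal V}

\begin{document}

\title{\bf Counter-propagating water waves for all times: density of periodic solutions in the KdV regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider two dimensional gravity water waves, periodic in space, in the KdV regime. Prescribe two arbitrary profiles, one for the right going and one for the left going wave. We prove that, if the water is shallow enough, there is a solution of the full water wave equations which starts arbitrarily close to these profiles, exists for all times, and is periodic in time in a slowly moving frame. If $\mu$ measures the ratio between depth and wave length, this solution stays within relative distance $O(\mu^2)$ of the sum of two decoupled KdV waves, uniformly for $t\in\R$. The profiles are not assumed to be small.
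\end{abstract}

\section{Introduction}

A water wave of length $\mu^{-1}$ and height $\mu^2$, measured in units of the depth, splits into two parts which travel in opposite directions and obey two decoupled Korteweg--de Vries equations. This has been proved for times of order $\mu^{-3}$ \cite{Cra85,SW00,BCL05,Lan13}, and higher order corrections are known on the same time scale \cite{Wri05}. Building on \cite{CG94}, Bambusi \cite{Bam} identified the two KdV equations as the first Birkhoff normal form of the system. He showed that the next order is still decoupled and integrable, and found evidence of an obstruction at order $\mu^7$. His approximation theorem is also limited to times of order $\mu^{-3}$, and he asks for longer ones.

Behind this request there is a basic question. On the circle all solutions of KdV are almost periodic, which explains the recurrence observed by Zabusky and Kruskal \cite{ZK65}. Is this behaviour only a transient for a real fluid, or do the Euler equations have solutions which display it forever?

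We prove that such solutions exist and that, in the limit $\mu\to0$, \emph{they are dense in the phase space}. Near any pair of profiles we construct a global solution of the water wave problem which is time periodic in a moving frame and is described by two KdV flows \emph{for all times}. In particular, trains containing any number of KdV solitons can overtake each other and collide head-on infinitely many times with no loss. This is an asymptotic form, for water waves, of Poincar\'e's conjecture that any motion of a Hamiltonian system can be approximated by periodic ones.

\vskip10pt

We now compare with earlier results. Standing gravity waves were constructed in \cite{PT01,IPT05}, and quasi-periodic ones in \cite{BBHM18,BFM24,FG24}. These solutions are perturbations of linear waves: the depth is fixed first, and then the amplitude is taken small. Here amplitude and dispersion are of the same size, and the limit is a large solution of a nonlinear equation. In the literature known to us, the only pure gravity waves proved to exist for all times in this regime are the steady ones, namely solitary and cnoidal waves (see e.g.\ \cite{Lit57}). Periodically repeated elastic collisions were found numerically by Wilkening \cite{Wil15}. The persistence of large finite gap solutions is known for perturbations of the KdV equation itself \cite{Kuk98,KP03,BKM21}. Water waves are not a perturbation of that kind, since their frequencies grow like $|j|^{1/2}$ rather than $j^3$. For the KdV approximation of some model equations on long, finite, time intervals see \cite{HJ26a,HJ26b}.

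\vskip10pt

The proof has three main steps. First we approximate the given profiles by a \emph{completely resonant} finite gap torus. In this way there is only one time frequency, however many gaps are open. The use of resonant tori goes back to Birkhoff and Lewis; see \cite{BB05} for PDEs. We select a reversible orbit on the torus and construct from it a solution up to an error $O(\mu^N)$, with $N$ arbitrary. After this, any loss of a fixed power of $\mu$ is harmless.

Second, we study the linearized equation at wave numbers larger than a power of $\mu^{-1}$. There the bottom is not felt. We straighten the trajectories of the surface particles and reduce to constant coefficients, following \cite{PT01,IP11,AM09}.

The main difficulty is the remaining range of wave numbers, which covers the whole transition from shallow to deep water. We do not diagonalize the operator there. We show that an approximate zero mode cannot charge bounded wave numbers, since it would converge to a zero mode of the linearized KdV equation. On all the other wave numbers, Dirichlet's principle shows that the operator is monotone in the depth. Small eigenvalues are then avoided by varying the depth, as is done with the frequency in \cite{BBP10}. A Newton scheme with approximate inverses \cite{Zeh75} concludes the proof.

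Sect.~\ref{main} contains the statement and Sect.~\ref{prel} the preliminaries. The approximate solution is constructed in Sect.~\ref{app}. The linearized operator is studied in Sects.~\ref{high} and \ref{depth}, and the iteration is carried out in Sect.~\ref{newton}.

\section{Main result}\label{main}

Let $x\in\T:=\R/2\pi\Z$ and $\ep:=\mu^2$. In the KdV scaling the water wave equations are
\begin{equation}\label{WW}
\eta_t=G(\eta)\psi\ ,\qquad
\psi_t=-\eta-\frac\ep2\psi_x^2+\frac{\ep^2}2\,\frac{(G(\eta)\psi+\ep\eta_x\psi_x)^2}{1+\ep^3\eta_x^2}\ .
\end{equation}
Here $G(\eta)\psi:=(\ep^{-1}\Phi_z-\ep\eta_x\Phi_x)|_{z=\ep\eta}$, where
$$
\ep\Phi_{xx}+\Phi_{zz}=0\ \ \text{for }-1<z<\ep\eta\ ,\qquad \Phi_z|_{z=-1}=0\ ,\qquad\Phi|_{z=\ep\eta}=\psi\ .
$$
These are the exact equations for unit gravity, wave length $2\pi$, depth $\mu$, elevation $\mu^3\eta$, surface potential $\mu^{5/2}\psi$ and time $\mu^{-1/2}t$. We use the characteristic variables
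$$
r:=\tfrac12(\eta+\psi_x)\ ,\qquad s:=\tfrac12(\eta-\psi_x)\ ,
$$
and the two KdV equations
\begin{equation}\label{KdV}
\mathsf r_\tau+\tfrac16\mathsf r_{xxx}+\tfrac32\mathsf r\mathsf r_x=0\ ,\qquad
\mathsf s_\tau-\tfrac16\mathsf s_{xxx}-\tfrac32\mathsf s\mathsf s_x=0\ .
\end{equation}
We denote by $H^k_0$ the functions in $H^k(\T)$ with zero mean.

\begin{theorem}\label{teo}
Let $k\ge3$ be an integer, $r_0,s_0\in H^k_0$ and $\delta>0$. There exist finite gap solutions $\mathsf r,\mathsf s$ of \eqref{KdV} with
\begin{equation}\label{close}
\|\mathsf r(0)-r_0\|_{H^k}+\|\mathsf s(0)-s_0\|_{H^k}<\delta\ ,
\end{equation}
and constants $C,\ep_*>0$, such that for every $0<\ep<\ep_*$ the system \eqref{WW} has a solution $(\eta,\psi)\in C^1(\R;H^{k+1}\times H^{k+1})$ with the following properties.
\begin{itemize}
\item[(i)] For some $c_0$ with $|c_0|\le\delta\ep$, the function $(\eta,\psi_x)(t,x-c_0t)$ is periodic in $t$, with a period not larger than $C/\ep$.
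\item[(ii)] There are $\ep'$ and $c_\pm$, with $|\ep'-\ep|+|c_\pm-1|\le C\ep^2$, such that for all $t\in\R$
$$
\|r(t,\cdot)-\mathsf r(\ep't,\cdot-c_+t)\|_{H^k}+\|s(t,\cdot)-\mathsf s(\ep't,\cdot+c_-t)\|_{H^k}\le C\ep\ .
$$
\end{itemize}
\end{theorem}

A Galilean transformation removes the moving frame, at the price of adding the constant $c_0/\ep$ to $\psi_x$. Letting $\delta\to0$ slowly with $\ep$, we get the following.

\begin{corollary}
Allow a uniform horizontal current, that is, only require $\psi_x$ to be periodic. For all $r_0,s_0\in H^k_0$ and all small $\ep$, there is a solution of \eqref{WW} for which $(\eta,\psi_x)$ is periodic in time, and these solutions satisfy $(r,s)|_{t=0}\to(r_0,s_0)$ in $H^k\times H^k$ as $\ep\to0$.
\end{corollary}

\begin{remark}
The mean of $\eta$ is $O(\ep)$ but is not prescribed. It is the parameter which absorbs the small divisors, and this is why no value of $\ep$ is excluded. The theorem is a density statement: we do not claim that the solution with datum exactly $(r_0,s_0)$ is global, nor that our solutions are stable.
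\end{remark}

\section{Preliminaries}\label{prel}

We fix $\beta:=\sqrt2$ and, on $\T^2\ni(\theta,x)$, the vector field
$$
Y:=\partial_\theta+\beta\partial_x\ .
$$
It multiplies $e^{i(\ell\theta+jx)}$ by $i\varpi$, where $\varpi:=\ell+\beta j$. Since $|\varpi|\gtrsim(|\ell|+|j|)^{-1}$, the inverse of $Y$ on functions with zero mean loses one derivative. The words \emph{even} and \emph{odd} refer to the simultaneous change of sign of all the variables. Mean values are denoted by $\langle\cdot\rangle$.

\subsection{Periodic solutions of KdV}

We use the Birkhoff coordinates of \cite{KP03}, rescaled to fit \eqref{KdV}. They are given by one map $u\mapsto(z_j)_{j\ge1}$ which, for every integer $k\geq0$, is a real analytic diffeomorphism of $H^k_0$ onto the complex sequences with $\sum j^{2k+1}|z_j|^2<\infty$. Setting $I_j:=|z_j|^2$, it has the following properties.
\begin{itemize}
\item[(K1)] The first equation in \eqref{KdV} becomes $\dot z_j=i\omega_j(I)z_j$, and $\partial_x$ becomes the vector field $(ijz_j)$. The reflection $x\to-x$ becomes $z\to\bar z$ (for this see \cite{KM20}).
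\item[(K2)] For $I=(I_1,\dots,I_n,0,\dots)$, the $\omega_j$ are real analytic on $[0,\infty)^n$, and $\omega_j=j^3/6+\kappa_0I_j+O(|I|^2)$ with $\kappa_0\ne0$. The functions $\omega_j-j^3/6$ and their first derivatives are $O(j)$, locally uniformly in $I$.
\end{itemize}

\begin{lemma}\label{kdv}
There exist $0<\nu_0<\delta/2$, $\tau_0\in\R$ and even functions $u^\pm\in C^\infty(\T^2)$ with zero mean in $x$, such that:
\begin{itemize}
\item[(a)] $\nu_0Yu^\pm\pm\partial_x\big(\frac16u^\pm_{xx}+\frac34(u^\pm)^2\big)=0$;
\item[(b)] the functions $u^\pm\big(\nu_0(\tau+\tau_0),x+\beta\nu_0(\tau+\tau_0)\big)$ are finite gap solutions $\mathsf r$, $\mathsf s$ of \eqref{KdV} which fulfill \eqref{close};
\item[(c)] among functions with zero mean in $x$, the operators
$$
\cK^\pm\varphi:=\nu_0Y\varphi\pm\partial_x\big(\tfrac16\varphi_{xx}+\tfrac32u^\pm\varphi\big)
$$
map the smooth even ones bijectively onto the smooth odd ones, and have no even kernel in $L^2$.
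\end{itemize}
\end{lemma}

\proof By density we may assume that only the first $n$ actions of $r_0$ and $s_0$ are nonzero. Let $\omega:=(\omega_1,\dots,\omega_n)$. Where $\det\partial_I\omega\ne0$ we use $\omega$ as coordinates and define
$$
\Lambda_j:=\sum_{i\le n}\omega_i\frac{\partial\omega_j}{\partial\omega_i}-\omega_j\ ,\qquad j>n\ .
$$
By (K2), at $I=0$ the determinant is nonzero and $\Lambda_j=-j^3/6$. Moreover $\Lambda_j=-j^3/6+O(j)$ locally uniformly. By analyticity there is an open dense subset of $(0,\infty)^n$ on which $\det\partial_I\omega\ne0$ and $|\Lambda_j|\asymp j^3$ for all $j>n$, locally uniformly.

Choose $I^+,I^-$ in this set, close to the actions of $r_0,s_0$, and such that the $2n$ frequencies $\omega(I^\pm)$ are rationally independent. The solution of \eqref{KdV} issuing from the real point $z_j^\pm=(I_j^\pm)^{1/2}$ is dense in its torus. Hence at some time $\tau_0$ it is at distance less than $\delta$ from $(r_0,s_0)$. This property survives small changes of $I^\pm$.

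For small $\nu$ we can therefore choose integers $n_j^\pm$ and move the actions slightly so that
\begin{equation}\label{res}
\pm\omega_j(I^\pm)=\nu(n_j^\pm+\beta j)\ ,\qquad j\le n\ .
\end{equation}
With $n_j^\pm$ fixed, \eqref{res} defines $I^\pm(\nu)$ for $\nu$ in a small interval. For $j>n$ one has $\frac d{d\nu}(\omega_j/\nu)=\Lambda_j/\nu^2$. Thus the set where $\pm\omega_j/\nu-\beta j$ is at distance less than $\gamma j^{-2}$ from $\Z$ has measure $O(\gamma j^{-2})$. So there are $\nu=\nu_0$ and $\gamma>0$ with
\begin{equation}\label{mel}
|\nu_0(\ell+\beta j)\mp\omega_j(I^\pm)|\ge\gamma\nu_0j^{-2}\ ,\qquad \ell\in\Z\ ,\ j>n\ .
\end{equation}
Let $u^\pm(\theta,\cdot)$ have coordinates $(I_j^\pm)^{1/2}e^{in_j^\pm\theta}$. Then (K1) gives evenness, (a) and (b).

The differential of the Birkhoff map puts $\cK^\pm$ in block form and respects parity. The blocks with $j>n$ are $\nu_0(\partial_\theta+i\beta j)\mp i\omega_j$. By \eqref{mel} they are invertible with a loss of two powers of $j$. In action angle variables the remaining block is
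$$
(\dot I,\dot\vartheta)\mapsto(\nu_0\partial_\theta\dot I,\ \nu_0\partial_\theta\dot\vartheta\mp\partial_I\omega\,\dot I)\ .
$$
It maps (even, odd) pairs bijectively onto (odd, even) pairs, the mean of $\dot I$ being fixed by the mean of the second equation. Finally, $\partial_x^{-1}\cK^\pm$ is symmetric and its range contains all the smooth even functions with zero mean in $x$. So it has no even kernel in $L^2$. \qed

From now on $\nu_0$ and $u^\pm$ are fixed, and all constants may depend on them.

\subsection{The functional equation}

Let $M$ be a large integer, and put
$$
\ep\in\Delta_M:=\Big[\frac1{\nu_0(M+1)},\frac1{\nu_0M}\Big]\ ,\qquad
\nu:=\frac1{M\ep}=\nu_0+O(\ep)\ ,\qquad\cD:=\frac1MY\ .
$$
We look for solutions of \eqref{WW} of the form
\begin{equation}\label{ansatz}
U(t/M,\,x+c_0t)\ ,\qquad c_0=\beta/M+\ep c\ ,
\end{equation}
where $U=(\eta,\psi)$ is defined on $\T^2$, with $\eta$ even and $\psi$ odd. If $\mathcal X$ is the vector field in \eqref{WW}, the equation is
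$$
F(U,c):=(\cD+\ep c\,\partial_x)U-\mathcal X(U)=0\ .
$$
Define
$$
B:=\ep^2\,\frac{G(\eta)\psi+\ep\eta_x\psi_x}{1+\ep^3\eta_x^2}\ ,\qquad V:=\ep(\psi_x-B\eta_x)\ ,
$$
$$
D_t:=\cD+(\ep c+V)\partial_x\ ,\qquad a:=1+D_tB\ .
$$
The shape derivative formula \cite[Theorem 3.21]{Lan13} gives the usual form of the linearized equation. For any $U$, setting $\varphi:=\dot\psi-B\dot\eta$, the equation $d_UF\,\dot U=(f_1,f_2)$ is equivalent to
\begin{equation}\label{lin}
-D_t^*\dot\eta-G(\eta)\varphi=f_1\ ,\qquad D_t\varphi+a\dot\eta=f_2-Bf_1\ .
\end{equation}

We also require that a diffeomorphism $X(\theta,y):=(\theta,y+\xi(\theta,y))$, with $\xi$ odd, conjugates $D_t$ to $\cD$. This means
$$
E:=\cD\xi-\ep c-V\circ X=0\ .
$$
The unknown is thus $w:=(U,\xi,c)$ and the equation is $\cF(w):=(F,E)=0$. The components of $\cF$ are odd, even and even. We write $J:=1+\xi_y$, and keep the names $Y$ and $\cD$ in the variables $(\theta,y)$.

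\subsection{Tame estimates}

We denote by $|\cdot|_\ts$ the norm of $H^\ts(\T^2)$. For a family depending on $\ep$ in a subset of $\Delta_M$, we denote by $\|\cdot\|_\ts$ the sum of the supremum of $|\cdot|_\ts$ and of the Lipschitz constant in this norm. We write $\alpha\preceq\alpha'$ if $\alpha\le M^C\alpha'$, where $C$ may depend on the Sobolev indices. \emph{It never depends on the large exponents $A$, $D$, $N$ introduced below.}

The letter $\sigma$ denotes a loss of derivatives independent of $\ts$, which we increase finitely many times. We only consider $w$ such that $\ep\eta$, $\ep\eta_x$, $\xi_y$ and $a-1$ are uniformly small and $\|w\|_\sigma\le M^{\sigma+4}$. A function $g(w)$ is \emph{tame}, and an operator $T(w)$ is \emph{tame of order $d$}, if
$$
|g|_\ts\preceq1+|w|_{\ts+\sigma}\ ,\qquad
|Tf|_\ts\preceq|f|_{\ts+d}+|w|_{\ts+\sigma}|f|_\sigma\ ,\qquad\ts\ge0\ .
$$
Products, compositions and inverses of diffeomorphisms preserve tameness, by the usual Moser estimates \cite{Ham82}. Multiplication by a tame function and composition with a tame diffeomorphism have order $0$. The derivatives of these objects in $w$ and $\ep$ obey analogous bounds, so one also gets tame estimates in the norms $\|\cdot\|_\ts$.

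We will use the Dirichlet--Neumann operator in the variable $y$,
$$
\tilde G\phi:=J\,\big(G(\eta)(\phi\circ X^{-1})\big)\circ X\ .
$$
It is symmetric for each $\theta$. Put $\mathsf h:=1+\ep\,\eta\circ X$ and flatten the fluid domain by $(y,z)\mapsto(y+\xi,z\mathsf h-1)$. Dirichlet's principle becomes
\begin{equation}\label{dir}
\int_\T\phi\,\tilde G\phi\,dy=\min_{\Phi|_{z=1}=\phi}\int_0^1\!\!\int_\T\Big[\frac{\mathsf h}J\Big(\Phi_y-z\frac{\mathsf h_y}{\mathsf h}\Phi_z\Big)^2+\frac J{\ep\mathsf h}\Phi_z^2\Big]dy\,dz\ .
\end{equation}

We recall two standard facts (see \cite[Chapters 2 and 3]{Lan13}). The first is that $G$, $\tilde G$ and their derivatives in $w$ and $\ep$ are tame. This follows by differentiating the Euler--Lagrange equation of \eqref{dir} in $y$, $\theta$ and the parameters and applying the energy estimate. The constants are powers of $M$ because the ellipticity ratio is $O(M)$.

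The second is the shallow water expansion. With $v:=\psi_x$,
\begin{equation}\label{sw}
G(\eta)\psi\sim-\partial_x\mathsf q\ ,\qquad\mathsf q=v+\ep\big(\eta v+\tfrac13v_{xx}\big)+\cdots\ .
\end{equation}
The coefficients of $\mathsf q$ are differential polynomials in $\eta,v$. The expansion holds to any order in $C^\infty(\T)$, uniformly for $\eta,v$ in bounded subsets of $C^\infty(\T)$. To obtain it one truncates the series $\sum_n\frac{(-\ep)^n}{(2n)!}(1+z)^{2n}\partial_x^{2n}\Phi|_{z=-1}$ and estimates the error by the same energy inequality.

\section{The approximate solution}\label{app}

In this section and in Sect.~\ref{depth}, when $u^\pm$ appear in the expansion of a function of $(\theta,x)$, they are evaluated at $(\theta,x\mp M\theta)$.

\begin{proposition}\label{approx}
For every $N$ and all large $M$ there are smooth families $w^0=(U^0,\xi^0,c^0)$ and $U^c$, defined for $\ep\in\Delta_M$ and having the required parities, with the following properties.
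\begin{itemize}
\item[(i)] For $\ts\le N$ one has $\|w^0\|_\ts+\|U^c\|_\ts\le M^{\ts+3}$ and
$$
\|\cF(w^0)\|_\ts+\|d_UF(U^0,c^0)\,U^c+\ep\,\partial_xU^0\|_\ts\le M^{-N}\ .
$$
\item[(ii)] Uniformly in $\theta$, and together with any fixed number of space derivatives,
$$
\eta^0=u^++u^-+O(\ep)\ ,\qquad\psi^0_x=u^+-u^-+O(\ep)\ ,\qquad a=1+O(\ep^2)\ ,
$$
$$
\xi^0=O(\ep)\ ,\qquad J=1-\ep(u^++u^-)+O(\ep^2)\ ,\qquad c^0=O(\ep)\ .
$$
The derivatives in $\ep$ of $\ep\eta^0$, $\xi^0$ and $a$ are $O(1)$.
\item[(iii)] $dV(U^0)U^c=\ep g+O(\ep^2)$, with $g$ bounded and of zero mean in $x$.
\end{itemize}
\end{proposition}

\proof We first work with formal series in $\ep$, $\nu-\nu_0$ and $c$. Their coefficients are smooth functions of $(\theta,x_+,x_-)\in\T^3$, to be evaluated later at $x_\pm=x\mp M\theta$. Accordingly we set
$$
\partial_x=\partial_++\partial_-\ ,\qquad\cD=\partial_--\partial_++\ep\nu Y\ ,\qquad Y=\partial_\theta+\beta\partial_x\ .
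$$
We denote by $j_\pm$ the wave numbers dual to $x_\pm$. We use twice the formal implicit function theorem: if the linearization at zero value of the parameters is bijective, the equations can be solved order by order.

\emph{The wave.} By \eqref{sw}, with $\partial_t:=\cD+\ep c\,\partial_x$, we have to solve
\begin{equation}\label{formal}
\partial_t\eta+\partial_x\mathsf q=0\ ,\qquad\partial_tv+\partial_x\mathsf p=0\ ,\qquad\langle\mathsf p\rangle=0\ ,
\end{equation}
where $\mathsf p=\eta+\frac\ep2v^2+O(\ep^2)$ is minus the right side of the second equation in \eqref{WW}. Write $\eta=\bar\eta+r+s$ and $v=r-s$. Here $\bar\eta$ is a constant, and $r,s$ are even and have no modes with $j_++j_-=0$. The first two equations become
$$
2\partial_-r+\ep N^+=0\ ,\qquad-2\partial_+s+\ep N^-=0\ ,
$$
$$
N^+=(\nu Y+c\,\partial_x)r+\partial_x\big(\tfrac12\eta v+\tfrac16v_{xx}+\tfrac14v^2\big)+O(\ep)\ ,
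$$
$$
N^-=(\nu Y+c\,\partial_x)s+\partial_x\big(\tfrac12\eta v+\tfrac16v_{xx}-\tfrac14v^2\big)+O(\ep)\ .
$$
Let $\langle\cdot\rangle_\pm$ be the mean in $x_\pm$. Put $r=r^\flat+\ep r^\sharp$ with $r^\flat=\langle r\rangle_-$, and $s=s^\flat+\ep s^\sharp$ with $s^\flat=\langle s\rangle_+$. The system is now
$$
\langle\mathsf p\rangle=0\ ,\qquad\langle N^\pm\rangle_\mp=0\ ,
$$
$$
2\partial_-r^\sharp=\langle N^+\rangle_--N^+\ ,\qquad2\partial_+s^\sharp=N^--\langle N^-\rangle_+\ .
$$
When the parameters vanish, the first equation is $\bar\eta=0$ and the next two are those of Lemma \ref{kdv}(a). So we take $r^\flat=u^+$ and $s^\flat=u^-$, and the last two equations give $r^\sharp,s^\sharp$. The linearization is triangular, with diagonal $1,\cK^+,\cK^-,2\partial_-,2\partial_+$. It is bijective by Lemma \ref{kdv}(c), and we obtain a formal solution.

\emph{The conjugacy.} Put $\xi=\ep\zeta$ and $c=\ep c'$. Since $V/\ep=v+O(\ep^2)$, the equation $E=0$ reads
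$$
(\partial_--\partial_++\ep\nu Y)\zeta=\ep c'+v+\ep\zeta\,v_x+O(\ep^2)\ .
$$
Let $P$ be the projector on the modes with $j_+=j_-$. It annihilates $r^\flat$ and $s^\flat$, so we can divide the $P$ component of the equation by $\ep$. At $\ep=0$, $\nu=\nu_0$ we get
$$
(\partial_--\partial_+)(1-P)\zeta=u^+-u^-\ ,
$$
$$
\nu_0YP\zeta-c'=P\big(r^\sharp-s^\sharp+(u^+-u^-)_x\,(1-P)\zeta\big)\ .
$$
This system is linear and triangular. It determines the odd function $\zeta$ and the constant $c'$ for any even right side, because $\beta$ is Diophantine. Hence there is a formal solution $\zeta,c'$, in powers of $\ep$ and $\nu-\nu_0$.

At leading order $(1-P)\zeta=-\partial_x^{-1}(u^++u^-)$. We claim that $P\zeta$ depends only on $\theta$. Applying $P$ to the terms of order $\ep$ in the first equation of \eqref{formal} gives $\partial_xP(r^\sharp-s^\sharp)=0$. The mixed terms of $(u^+-u^-)_x\,\partial_x^{-1}(u^++u^-)$ carry the factor $j_+/j_--j_-/j_+$, which vanishes on the range of $P$. The other terms are projected to functions of $\theta$. This proves the claim, and so $\xi_x=-\ep(u^++u^-)+O(\ep^2)$.

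\emph{Truncation.} Truncate the series at a degree $N'\gg N$, set $\nu=1/(M\ep)$ and $x_\pm=x\mp M\theta$, and let $|c-c^0|\le\ep$, where $c^0$ is the truncation of $\ep c'$. Define $\psi:=\partial_x^{-1}v+\bar\psi(\theta)$, where $\bar\psi$ is odd and $-M^{-1}\partial_\theta\bar\psi$ is the mean of $\mathsf p$ in $x$ minus its mean on $\T^2$. The means of $\mathsf p$ on $\T^2$ and on $\T^3$ differ by $O(M^{-\infty})$.

This gives a family $U(\ep,c)$. By \eqref{sw}, the residual $F(U(\ep,c),c)$ is uniformly $O(M^{-N'+C})$, and so is $E$ at $c=c^0$. Each derivative of the residuals in $\theta,x,\ep,c$ is bounded by a power of $M$ which does not depend on $N'$. By interpolation, any fixed number of derivatives are $O(M^{-N-1})$ if $N'$ is large. In the same way $V$ and $a$ agree, with derivatives, with their truncated series.

Let $U^0$ and $U^c$ be the values of $U$ and $\partial_cU$ at $c=c^0$. This gives (i). Properties (ii) and (iii) are read off the series, using $\partial_\ep\nu=-\nu/\ep$ and taking $g=\partial_cv$. \qed

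In what follows $\cU$ is the set of smooth families $w$, defined on subsets of $\Delta_M$, which have the required parities and satisfy
$$
\|w-w^0\|_{\ts_0}\le M^{-A}\ .
$$
The index $\ts_0$ is larger than all the finitely many low indices occurring in Sects.~\ref{high} and \ref{depth} and in Lemma \ref{ainv}. The exponent $A$ is large, and $N\ge A+\ts_0$.

\section{The linearized operator at high frequency}\label{high}

In \eqref{lin} replace $D_t$ by $D_t+(E\circ X^{-1})\partial_x$, leaving $a$ unchanged. This defines an operator $\tilde L$, which coincides with $d_UF$ when $E=0$. The new vector field is conjugated by $X$ to $\cD$. Eliminating $\dot\eta$ and setting $\phi:=\varphi\circ X$, the equation $\tilde L\dot U=(f_1,f_2)$ becomes
\begin{equation}\label{scalar}
\cL\phi=\cD\big(\rho\,(f_2-Bf_1)\circ X\big)-J\,f_1\circ X\ ,
\end{equation}
where
$$
\cL:=\tilde G+\cD\rho\,\cD\ ,\qquad\rho:=\frac J{a\circ X}\ .
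$$
The operator $\cL=\cL(w)$ is symmetric, and we have to invert it on real odd functions. For $w\in\cU$, Proposition \ref{approx} gives
\begin{equation}\label{rho}
\sup|\rho-1|=O(\ep)\ ,\qquad\sup|\rho(\ep_1)-\rho(\ep_2)|=O(|\ep_1-\ep_2|)\ .
\end{equation}

\subsection{Reduction to a differential operator}

We call \emph{smooth integral of $\phi$} an expression
$$
R\phi(\theta,y)=\int_\T\big(k_0(\theta,y,y')\,\phi(\theta,y')+k_1(\theta,y,y')\,(Y\phi)(\theta,y')\big)\,dy'
$$
whose kernels are tame functions on $\T^3$. Such an $R$ is tame of order $1$. If $\cL\phi=f$, we abbreviate
$$
\mathcal R_\ts:=|f|_{\ts+\sigma}+|\phi|_{\ts-1/4}+|w|_{\ts+\sigma}\big(|\phi|_\sigma+|f|_\sigma\big)\ ,\qquad\ts\ge2\ .
$$

\begin{lemma}\label{smooth}
The function $\tilde G\phi-\mu^{-1}|D_y|\phi$ is a smooth integral of $\phi$. If $\cL\phi=f$, every smooth integral fulfills $|R\phi|_{\ts+2}\preceq\mathcal R_\ts$.
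\end{lemma}

\proof Fix $\theta$. In physical variables, with the bottom on the real axis, the surface is the curve $Z(y)=y+\xi+i\mu\mathsf h$. The complex velocity $W$ extends by reflection to a periodic holomorphic function between $\bar Z$ and $Z$. Moreover
$$
\Gamma:=W(Z)Z_y=\phi_y-i\mu\tilde G\phi\ .
$$
The Cauchy--Plemelj formula gives
$$
\Gamma(y)=\frac{Z_y(y)}{2\pi i}\,{\rm p.v.}\!\int_\T\Big[\Gamma(y')\cot\frac{Z(y)-Z(y')}2-\overline{\Gamma(y')}\cot\frac{Z(y)-\overline{Z(y')}}2\Big]dy'\ .
$$
The second cotangent is tame, because the two curves are at distance at least $\mu$. The function $Z_y(y)\cot\frac{Z(y)-Z(y')}2-\cot\frac{y-y'}2$ is tame, because $Z_y$ is close to $1$. Taking the imaginary part, and moving the symmetric operator $\tilde G$ and $\partial_{y'}$ onto the kernels, we get the first statement.

The $y$ derivative of a smooth integral is a smooth integral. For the $\theta$ derivative, write $\partial_\theta=Y-\beta\partial_{y'}$ under the integral sign and integrate by parts. The only new term contains
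$$
Y^2\phi=\rho^{-1}\big(M^2f-M^2\tilde G\phi-(Y\rho)Y\phi\big)\ ,
$$
and again $\tilde G$ can be moved onto the kernel. So $\partial_\theta R\phi$ is a smooth integral of $\phi$ plus a smooth integral of $f$. Iterating, the derivatives of $R\phi$ of order at most $4$ are bounded in $H^{\ts-2}$ by $M^C\mathcal R_\ts$. \qed

Let $\phi_+$ be the projection of $\phi$ on the wave numbers $j>0$. The commutator of this projection with $\rho$ has a tame kernel, and the mean of $\phi$ in $y$ is a smooth integral. So Lemma \ref{smooth} gives, for real $\phi$,
\begin{equation}\label{local}
|\phi|_\ts\preceq|\phi_+|_\ts+\mathcal R_\ts\ ,\qquad|\cP\phi_+|_{\ts+1}\preceq\mathcal R_\ts\ ,\qquad
\cP:=Y\rho Y-i\frac{M^2}\mu\partial_y\ .
\end{equation}

\subsection{Reduction to constant coefficients}

Let $\kappa:=\langle\rho^{-1/2}\rangle$ and let $p$ be the solution with zero mean of $1+Yp=\rho^{-1/2}/\kappa$. The map $\Theta:={\rm id}+(1,\beta)p$ has Jacobian $1+Yp$, which is close to $1$. So it is a tame diffeomorphism of $\T^2$. In the coordinates it defines, $\kappa^2\cP$ becomes
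$$
Y^2+\tfrac12(Y\log\tilde\rho)Y-im(\partial_y+\tilde pY)\ ,\qquad m:=\frac{M^2\kappa^2}\mu\ ,
$$
with $\tilde\rho:=\rho\circ\Theta^{-1}$ and $\tilde p:=p_y\circ\Theta^{-1}$. Put $b:=m\langle\tilde p\rangle$ and let $g$ be the real solution with zero mean of $2Yg=m\tilde p-b$. Conjugating by the bounded factor $\tilde\rho^{-1/4}e^{ig}$ we obtain
$$
\cP_1:=Y^2-ibY-im\partial_y+q\ ,
$$
with a tame complex function $q$. By \eqref{local}, the function $\chi:=\tilde\rho^{1/4}e^{-ig}\,\phi_+\circ\Theta^{-1}$ fulfills
\begin{equation}\label{chi}
|\phi|_\ts\preceq|\chi|_\ts+\mathcal R_\ts\ ,\qquad|\cP_1\chi|_{\ts+1}+|\chi|_{\ts-1/4}\preceq\mathcal R_\ts\ .
\end{equation}

Define constants $q_0,q_1$ and tame functions $\alpha_1,\alpha_2$ with zero mean by
$$
Y\alpha_1+\bar q=q_0\ ,\qquad Y\alpha_2+(\cP_1^*-q_0)\alpha_1=q_1\ .
$$
For $\varpi\ne0$ put
$$
\vartheta:=(2i\varpi)^{-1}\ ,\qquad\alpha:=1+\vartheta\alpha_1+\vartheta^2\alpha_2\ ,
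$$
$$
\lambda_{\ell j}(w):=mj-\varpi^2+b\varpi+q_0+\vartheta q_1\ .
$$
A direct computation gives
\begin{equation}\label{wkb}
(\cP_1^*-\lambda_{\ell j})\big(\alpha\,e^{i(\ell\theta+jy)}\big)=(\vartheta^2\alpha_3+\vartheta^3\alpha_4)\,e^{i(\ell\theta+jy)}\ ,
\end{equation}
where $\alpha_3:=(\cP_1^*-q_0)\alpha_2-q_1\alpha_1$ and $\alpha_4:=-q_1\alpha_2$.

The numbers $m,b,q_0,q_1$ and their Lipschitz constants in $\ep$ are bounded by a power of $M$. We fix $j_*$, a power of $M$, such that $j_*^{1/8}$ is larger than these bounds and than $M^8$. Let $m_*:=M^2(M\nu_0)^{1/2}$, so that $m/m_*=1+O(\ep)$. The singular sites are
$$
\Sigma:=\big\{(\ell,j)\ :\ j\ge j_*\ ,\ \tfrac12m_*j\le\varpi^2\le2m_*j\big\}\ ,
$$
and the nonresonance condition is
\begin{equation}\label{dio}
|\lambda_{\ell j}(w)|\ge j^{-3/4}\ ,\qquad(\ell,j)\in\Sigma\ .
\end{equation}

\begin{proposition}\label{apriori}
Let $w\in\cU$ and assume \eqref{dio} at a given $\ep$. If $\cL\phi=f$ is smooth, then the distribution $\phi$ is smooth, and $|\phi|_\ts\preceq\mathcal R_\ts$ for all $\ts\geq2$.
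\end{proposition}

\proof On $\Sigma$ we have $|\ell|\lesssim j$ and $|\vartheta|\le j^{-1/2}$. Pairing \eqref{wkb} with $\chi$, using \eqref{dio} and setting $\alpha_0:=1$, we get
$$
|\hat\chi_{\ell j}|\lesssim j^{3/4}\sum_{i=0}^2\big|(\bar\alpha_i\cP_1\chi)\hat{\ }_{\ell j}\big|+j^{-1/4}\sum_{i=1}^4\big|(\bar\alpha_i\chi)\hat{\ }_{\ell j}\big|\ .
$$
If $(\ell,j)\notin\Sigma$ and $|\ell|+|j|\ge j_*^2$, then $|mj-\varpi^2+b\varpi|\gtrsim|\ell|+|j|$. Hence
$$
(|\ell|+|j|)\,|\hat\chi_{\ell j}|\lesssim\big|(\cP_1\chi-q\chi)\hat{\ }_{\ell j}\big|\ .
$$
The remaining modes contribute at most $M^C|\chi|_{\ts-1/4}$ to $|\chi|_\ts$. Summing, and using \eqref{chi}, we obtain the estimate.

The same steps, without keeping track of the constants, show for every real $\ts$ that $\phi\in H^{\ts-1/4}$ implies $\phi\in H^\ts$. This gives smoothness. \qed

\begin{lemma}\label{measure}
Let $w\in\cU$ and $K\ge j_*$. The set of $\ep$ for which $|\lambda_{\ell j}(w)|<2j^{-3/4}$ for some $(\ell,j)\in\Sigma$ with $j\ge K$ has measure at most $K^{-1/8}$.
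\end{lemma}

\proof We have $m=M^2\ep^{-1/2}\kappa^2$, and $\kappa$ has Lipschitz constant $O(1)$ by \eqref{rho}. So $|m(\ep_1)-m(\ep_2)|\ge2|\ep_1-\ep_2|$. By the choice of $j_*$, on $\Sigma$ this gives $|\lambda_{\ell j}(\ep_1)-\lambda_{\ell j}(\ep_2)|\ge j|\ep_1-\ep_2|$. Each site therefore excludes a set of diameter at most $4j^{-7/4}$. There are $O(\sqrt{m_*j})$ sites with a given $j$, so the total measure is $O(m_*^{1/2}K^{-1/4})$. \qed

\section{Monotonicity in the depth}\label{depth}

Proposition \ref{apriori} controls $\phi$ up to a lower order norm. We now remove this term. Consider the form of $\cL(w^0)$,
$$
Q(\phi,\chi):=\big\langle\bar\chi\,\tilde G\phi-\rho\,\cD\phi\,\overline{\cD\chi}\big\rangle\ .
$$
Let $Q_0$ be the corresponding form for the fluid at rest. It is diagonal, with entries
$$
d_{\ell j}:=\mathsf g_j-\frac{\varpi^2}{M^2}\ ,\qquad\mathsf g_j:=\frac{j\tanh(\mu j)}\mu\ .
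$$
We use the energy norm
$$
|\phi|_{\rm en}^2:=\sum\mathsf e_{\ell j}|\phi_{\ell j}|^2\ ,\qquad
\mathsf e_{\ell j}:=\frac{j^2}{1+|j|/\sqrt M}+\frac{\varpi^2}{M^2}\asymp\mathsf g_j+\frac{\varpi^2}{M^2}\ ,
$$
which does not depend on $\ep\in\Delta_M$. By \eqref{dir} and Proposition \ref{approx}(ii),
\begin{equation}\label{QQ0}
|Q(\phi,\chi)-Q_0(\phi,\chi)|\le C\ep\,|\phi|_{\rm en}|\chi|_{\rm en}\ .
\end{equation}
Let $\cV_K$ be the space of real odd trigonometric polynomials with $|\ell|+|j|\le K$, and let $\Pi_K$ be the corresponding Fourier truncation.

\begin{lemma}\label{key}
Let $M$ be large, $K\ge M^2$ and $\ep\in\Delta_M$. Suppose that $\phi\in\cV_K$, $|\phi|_{\rm en}=1$, and
\begin{equation}\label{quasi}
|Q(\phi,\chi)|\le M^{-3}|\chi|_{\rm en}\ ,\qquad\chi\in\cV_K\ .
\end{equation}
Then $(\partial_\ep Q)(\phi,\phi)\le-1$.
\end{lemma}

\proof By parity, \eqref{quasi} extends to all complex trigonometric polynomials $\chi$ of degree at most $K$.

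\emph{Step 1. For any fixed $j_0$, the energy of the modes of $\phi$ with $|j|\le j_0$ tends to zero as $M\to\infty$, uniformly in $\ep,K,\phi$.}

From \eqref{QQ0} and \eqref{quasi} we get
\begin{equation}\label{conc}
\sum\Big(\frac{d_{\ell j}}{\mathsf e_{\ell j}}\Big)^2\mathsf e_{\ell j}|\phi_{\ell j}|^2\le C\ep^2\ .
\end{equation}
Given a large $R$, the modes with $|d_{\ell j}|\ge R\ep\,\mathsf e_{\ell j}$ thus carry energy $O(R^{-2})$. For large $M$, the other modes with $|j|\le j_0$ have $j\ne0$ and $\ell=\ell'\mp Mj$, with $|\ell'|\le C(j_0,R)$. It is therefore enough to show that $\phi_{\ell'\mp Mj,\,j}\to0$ for fixed $\ell'$ and $j\ne0$.

Take any sequence of data with $M\to\infty$. Along a subsequence all the numbers $ij\,\phi_{\ell'\mp Mj,\,j}$ converge. By Fatou's lemma their limits are the Fourier coefficients $\varphi^\pm_{\ell'j}$ of two even functions $\varphi^\pm\in L^2(\T^2)$ with zero mean in $y$.

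Test with $\chi=e^{i((\ell'\mp Mj)\theta+jy)}$. By Proposition \ref{approx}(ii), with $u:=u^++u^-$, we have $\rho=1-\ep u+O(\ep^2)$. By \eqref{sw} we also have
$$
\tilde G\chi=\mathsf g_j\chi-\partial_y\big(2\ep u\chi_y+O(\ep^2)\big)\ .
$$
Hence
\begin{equation}\label{test}
\ep^{-1}Q(\phi,\chi)=\ep^{-1}d_{\ell'\mp Mj,\,j}\;\phi_{\ell'\mp Mj,\,j}+\big\langle u\,(2\phi_y\bar\chi_y+\cD\phi\,\overline{\cD\chi})\big\rangle+O(\ep)\ ,
\end{equation}
and
$$
\ep^{-1}d_{\ell'\mp Mj,\,j}\to-\tfrac13j^4\pm2\nu_0j(\ell'+\beta j)\ .
$$

In the mean value in \eqref{test} expand $u^\pm$ in their rapidly convergent Fourier series. Each term involves one mode of $\phi$ of the form $(\ell''-Mj_++Mj_-,\ j_++j_-)$, with fixed $\ell'',j_+,j_-$. On such a mode $d\to4j_+j_-$. The terms coming from $u^\mp$ have $j_+j_-\ne0$, so they tend to zero by \eqref{conc}. The same is true for the terms with $j_+=j_-=0$. In the other terms $\cD$ can be replaced in the limit by $\mp\partial_y$. The left side of \eqref{test} tends to zero, and we obtain
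$$
\pm2\nu_0Y\varphi^\pm+\tfrac13\varphi^\pm_{yyy}+3(u^\pm\varphi^\pm)_y=0\ .
$$
This is $\cK^\pm\varphi^\pm=0$, so $\varphi^\pm=0$ by Lemma \ref{kdv}(c).

\emph{Step 2.} Let $\Phi$ be the minimizer in \eqref{dir}. The derivative of the minimum in $\ep$ is obtained by differentiating the coefficients at fixed $\Phi$. The derivatives of $\mathsf h$, $\mathsf h_y$, $J$ and $\rho$ are $O(1)$, and $\cD$ does not depend on $\ep$. Writing $\langle\cdot\rangle$ also for the mean in $(\theta,y,z)$, we find
$$
(\partial_\ep Q)(\phi,\phi)\le-\frac1{2\ep^2}\langle\Phi_z^2\rangle+C\ .
$$
The minimizer for the fluid at rest is
$$
\Phi^0=\sum\phi_{\ell j}\frac{\cosh(\mu jz)}{\cosh(\mu j)}\,e^{i(\ell\theta+jy)}\ .
$$
The two Dirichlet forms differ by a relative amount $O(\ep)$, so $\ep^{-1}\langle(\Phi_z-\Phi_z^0)^2\rangle\le C\ep^2$. An explicit integration gives
$$
\ep^{-1}\langle(\Phi^0_z)^2\rangle\ge C^{-1}\sum\min(1,\ep j^2)\,\mathsf g_j|\phi_{\ell j}|^2\ .
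$$
Since $Q_0(\phi,\phi)=O(\ep)$, we have $\sum\mathsf g_j|\phi_{\ell j}|^2\ge C^{-1}$. By Step 1, for large $M$ at least half of this sum comes from $|j|>j_0$. Therefore
$$
(\partial_\ep Q)(\phi,\phi)\le-C^{-1}j_0^2+C\ ,
$$
with $C$ independent of $j_0$. It remains to choose $j_0$ large. \qed

\begin{corollary}\label{matrix}
For $K\ge M^2$ and $\ep$ outside a set of measure $O(M^{-6})$,
\begin{equation}\label{mat}
|\phi|_0\le K^6\,|\Pi_K\cL(w^0)\phi|_0\ ,\qquad\phi\in\cV_K\ .
\end{equation}
\end{corollary}

\proof Order increasingly the $O(K^2)$ eigenvalues of $Q$ on $\cV_K$ with respect to the energy norm. They are Lipschitz in $\ep$. Almost everywhere, the derivative of each of them equals $(\partial_\ep Q)(\phi,\phi)$ for some normalized eigenvector $\phi$. By Lemma \ref{key} this derivative is at most $-1$ whenever the eigenvalue lies in $[-M^{-3},M^{-3}]$. So each eigenvalue has modulus at most $\gamma\le M^{-3}$ on a set of measure at most $2\gamma$.

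Since $|\phi|_0\le CM|\phi|_{\rm en}$, failure of \eqref{mat} forces an eigenvalue of modulus $O(M^2K^{-6})$. The total measure is $O(M^2K^{-4})$. \qed

\begin{proposition}\label{inverse}
If $A$ and $M$ are large, there is a set $\cO_0\subset\Delta_M$, whose complement has measure $O(M^{-6})$, with the following property. Let $w\in\cU$ be defined on a subset of $\cO_0$ on which \eqref{dio} holds. Then $\cL(w)$ is a bijection of the smooth odd functions, and
$$
\|\cL^{-1}f\|_\ts\preceq\|f\|_{\ts+\sigma}+\|w\|_{\ts+\sigma}\|f\|_\sigma\ .
$$
\end{proposition}

\proof Let $\phi$ be smooth and odd, $f=\cL\phi$ and $\ts_1:=\sigma+8$. By Proposition \ref{apriori} and interpolation,
\begin{equation}\label{s1}
|\phi|_{\ts_1}\le M^{C_1}\big(|f|_{\ts_1+\sigma}+|\phi|_0\big)\ .
\end{equation}
Let $\cO_0$ be the set where \eqref{mat} holds, for a $K$ to be chosen. Apply \eqref{mat} to $\Pi_K\phi$, and compare $\cL(w^0)\Pi_K\phi$ with $\cL(w)\phi$. This gives
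$$
|\phi|_0\le K^6|f|_0+M^{C_2}\big(K^{-2}+K^6M^{-A}\big)|\phi|_{\ts_1}\ .
$$
The exponents $C_1,C_2$ do not depend on $K$ or $A$. Choose $K:=M^{C_1+C_2+2}$, and then $A$ large. The term $|\phi|_0$ in \eqref{s1} is absorbed, and $|\phi|_{\ts_1}\preceq|f|_{\ts_1+\sigma}$. Proposition \ref{apriori} and interpolation then give the tame estimate of $|\phi|_\ts$ in terms of $f$, for every $\ts$.

Thus $\cL$ is injective and has closed range in the Fr\'echet space of smooth odd functions. An odd distribution which annihilates the range solves $\cL\phi=0$. It is smooth by Proposition \ref{apriori}, hence zero. So $\cL$ is onto. The Lipschitz estimate follows, after increasing $\sigma$, from the identity
$$
\cL_1^{-1}-\cL_2^{-1}=\cL_1^{-1}(\cL_2-\cL_1)\cL_2^{-1}
$$
for two values of $\ep$. \qed

\section{The Newton scheme and the proof of Theorem \ref{teo}}\label{newton}

\begin{lemma}\label{ainv}
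Let $A$ be large and let $w$ be as in Proposition \ref{inverse}. For a suitable $\sigma$, there is a linear operator $\cT=\cT(w)$ which respects the parities and satisfies
\begin{equation}\label{T1}
\|\cT f\|_\ts\preceq\|f\|_{\ts+\sigma}+\|w\|_{\ts+\sigma}\|f\|_\sigma\ .
\end{equation}
If in addition $\|w-w^0\|_{2\sigma}\le M^{-A}$, then
\begin{equation}\label{T2}
\|d\cF(w)\cT f-f\|_\sigma\preceq\|\cF(w)\|_{2\sigma}\|f\|_{2\sigma}\ .
\end{equation}
\end{lemma}

\proof By \eqref{scalar} and Proposition \ref{inverse}, $\tilde L$ has a tame inverse. Writing $\dot\xi=J\zeta$, we have
$$
dF\,\dot w=d_UF\,\dot U+\ep\dot c\,U_x\ ,\qquad
dE\,\dot w=J\,\cD\zeta+E_y\zeta-\ep\dot c-(dV\dot U)\circ X\ .
$$
Given $f=(f_1,f_2,f_3)$, put $U^*:=-\ep\tilde L^{-1}U_x$ and define $\cT f:=(\dot U,J\zeta,\dot c)$ by
$$
\dot U=\tilde L^{-1}(f_1,f_2)+\dot c\,U^*\ ,\qquad
\cD\zeta=J^{-1}\big(f_3+\ep\dot c+(dV\dot U)\circ X\big)\ .
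$$
The number $\dot c$ must make the mean of the last right side vanish. Its coefficient in that mean is
$$
\big\langle J^{-1}\big(\ep+(dV\,U^*)\circ X\big)\big\rangle\ .
$$
By Proposition \ref{approx}(i) and the definition of $\cU$, the function $\tilde L(U^*-U^c)$ is $\preceq M^{-A}$ in a low norm. Hence so is $U^*-U^c$. By Proposition \ref{approx}(ii) and (iii), the coefficient is $\ep+O(\ep^2)$ for large $A$. So $\dot c$ is determined, and \eqref{T1} holds. Finally
$$
d\cF\,\cT f-f=\big((d_UF-\tilde L)\dot U,\ E_y\zeta\big)
$$
is linear in $E$, which gives \eqref{T2}. \qed

We now fix $A$, and take $\sigma\ge\max(\ts_0,k+3)$ so large that Lemma \ref{ainv} holds and, for $\|w-w^0\|_{2\sigma}\le M^{-A}$,
$$
\|\cF(w)\|_\ts\preceq1+\|w\|_{\ts+\sigma}\ ,\quad
\|d\cF(w)h\|_\sigma\preceq\|h\|_{2\sigma}\ ,\quad
\|d^2\cF(w)[h,h]\|_\sigma\preceq\|h\|_{2\sigma}^2\ .
$$
Let $K_n:=M^{D(3/2)^n}$. We choose $D>A$ so large that $K_0$ dominates $j_*$ and all the powers of $M$ hidden below in the sign $\preceq$. Then we fix $N\ge30\sigma D$, and finally take $M$ large.

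\subsection{The iteration}

Start from $w_0:=w^0$ on $\cO_0$. Given $w_n$ on $\cO_n$, define
$$
\cO_{n+1}:=\big\{\ep\in\cO_n\ :\ |\lambda_{\ell j}(w_n)|\ge(1+2^{-n})j^{-3/4}\ \text{on }\Sigma\big\}\ ,
$$
and, on $\cO_{n+1}$,
$$
w_{n+1}:=w_n+h_n\ ,\qquad h_n:=-\Pi_{K_n}\cT(w_n)\cF(w_n)\ .
$$
Put $e_n:=\|\cF(w_n)\|_\sigma$ and $b_n:=1+\|w_n\|_{26\sigma}$. We claim that
\begin{equation}\label{ind}
e_n\le K_n^{-10\sigma}\ ,\qquad b_n\le K_n^{5\sigma}\ ,\qquad\|h_n\|_{2\sigma}\le K_n^{-7\sigma}\ .
\end{equation}
For $n=0$ the first two bounds follow from Proposition \ref{approx}(i). Assume them at step $n$, and assume the third at the previous steps, so that $\|w_n-w^0\|_{2\sigma}\le M^{-A}$. By \eqref{T1},
$$
\|h_n\|_{2\sigma}\preceq K_n^{2\sigma}e_n\ ,\qquad
\|\cF(w_n)\|_{25\sigma}+\|\cT\cF(w_n)\|_{24\sigma}\preceq b_n\ .
$$
This gives the third bound in \eqref{ind}, and $b_{n+1}\preceq K_n^{2\sigma}b_n$. The new error is the sum of the Taylor remainder, the error \eqref{T2} and the truncation error. Hence
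$$
e_{n+1}\preceq K_n^{4\sigma}e_n^2+\big(K_n^\sigma e_n+K_n^{-23\sigma}b_n\big)^2+K_n^{-22\sigma}b_n\preceq K_n^{-16\sigma}\ .
$$
Since $K_{n+1}=K_n^{3/2}$, the induction closes.

We estimate the excluded set. By Lemma \ref{measure}, $\cO_0\setminus\cO_1$ has measure at most $j_*^{-1/8}\le M^{-8}$. For $n\ge1$ and $(\ell,j)\in\Sigma$,
$$
|\lambda_{\ell j}(w_n)-\lambda_{\ell j}(w_{n-1})|\preceq j\,K_{n-1}^{-7\sigma}\ .
$$
If $j\le K_{n-1}$ this difference is less than $2^{-n}j^{-3/4}$, so these sites exclude nothing new. By Lemma \ref{measure}, $\cO_n\setminus\cO_{n+1}$ has measure at most $K_{n-1}^{-1/8}$. Thus the complement of $\cO_\infty:=\bigcap_n\cO_n$ in $\Delta_M$ has measure $O(M^{-6})$.

For $\ep\in\cO_\infty$ the sequence $w_n$ converges in $H^{2\sigma}$ to a limit $w$, with
\begin{equation}\label{limit}
\cF(w)=0\ ,\qquad|w-w^0|_{2\sigma}\le M^{-A}\ .
\end{equation}

\subsection{End of the proof}

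Let first $\ep\in\cO_\infty$. Then \eqref{ansatz} is a global solution of \eqref{WW} with the stated regularity. It fulfills (i), with period $2\pi M$ and $c_0=\ep(\beta\nu_0+O(\ep))$; recall that $\beta\nu_0<\delta$. By \eqref{limit} and Proposition \ref{approx}(ii), uniformly in $t\in\R$ and in $H^k$,
$$
r=u^+(t/M,\,x+c_0t-t)+O(\ep)\ ,\qquad s=u^-(t/M,\,x+c_0t+t)+O(\ep)\ .
$$
Put $\ep':=1/(M\nu_0)$ and $c_\pm:=1\mp\ep c$. Then $\ep'=\ep+O(\ep^2)$ and $c_\pm=1+O(\ep^2)$. By Lemma \ref{kdv}(b), the two leading terms are
$$
\mathsf r(\ep't-\tau_0,\,x-c_+t)\ ,\qquad\mathsf s(\ep't-\tau_0,\,x+c_-t)\ .
$$
Move the origin of time to a point $t_0\in2\pi\Z$ with $\ep't_0=\tau_0+O(\ep)$. Since $c_\pm t_0\in2\pi\Z+O(\ep)$, we obtain (ii).

Now let $\ep$ be any small number, and choose $M$ with $\ep\in\Delta_M$. The interval $\Delta_M$ has length of order $M^{-2}$, so there is $\tilde\ep\in\cO_\infty$ with $|\tilde\ep-\ep|=O(\ep^6)$. Let $(\tilde\eta,\tilde\psi)$ be the solution just constructed for $\tilde\ep$, and put $l:=(\tilde\ep/\ep)^{1/2}=1+O(\ep^5)$. The functions
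$$
\eta(t):=l^3\tilde\eta(l^{1/2}t)+\frac{l-1}\ep\ ,\qquad
\psi(t):=l^{5/2}\tilde\psi(l^{1/2}t)-\frac{l-1}\ep\,t
$$
describe the same physical flow, with a different reference level for the surface. They solve \eqref{WW} with the given $\ep$. Properties (i) and (ii) are preserved, with the period divided by $l^{1/2}$ and $c_0$, $\ep'$, $c_\pm$ multiplied by $l^{1/2}$. This proves Theorem \ref{teo}. \qed

\end{document}
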